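# Flows of k-convex hypersurfaces by powers of σ_k, and curvature estimates in every dimension

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $M\subset\mathbb R^{n+1}$ be a smooth closed hypersurface with outer normal $\nu$ and principal curvatures $\kappa$. It is *star-shaped* if $u=\langle X,\nu\rangle>0$, and *$k$-convex* if $\kappa\in\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$. We study the flow
$$\partial_tX=-|X|^{\alpha/\beta}\sigma_k^{1/\beta}\,\nu,\qquad \beta>0,\quad \alpha\ge k+\beta. \tag{1.1}$$
Put $\gamma=\binom nk^{1/\beta}$ and $\mu=(\alpha-k-\beta)/\beta$. Let $\phi(t)=e^{-\gamma t}$ if $\mu=0$, and $\phi(t)=(1+\mu\gamma t)^{-1/\mu}$ if $\mu>0$.

### Previous results

Li–Sheng–Wang [LSW] proved that $M_t/\phi(t)$ converges to a sphere when $\beta=1$ and $M_0$ is uniformly convex. Li–Xu–Zhang [LXZ] proved this for all $\beta>0$ if $k=1$ or $M_0$ is uniformly convex. They also showed that $\alpha\ge k+\beta$ is necessary. For $k$-convex star-shaped data with $k\ge2$, their main theorems require
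$$\beta\in(0,1]\cup\{k\}.$$
To my knowledge this is still the best known range. Sheng–Yang [ShY] allow more general radial weights with the same exponents. Sheng–Sheng–Yang [SSY] treat weights $f(\nu)|X|^\alpha$ for $\beta=1$ and strictly convex data.

The obstacle is the curvature estimate. Its stationary version, for $\sigma_k(\kappa)=f(X,\nu)$, was posed by Guan–Li–Li [GLL, Remark 3.5]. It is known for $k=2$ and for convex solutions [GRW], for $k=n-1,n-2$ [RW], and for semiconvex solutions [GRW, Lu, Z]. In 2026 Yan [Yan] proved it for $n\le 2k$, and Yang [Yang] independently for $n<2k$. I know of no result for general $f$ and general $k$-convex solutions when $3\le k<n/2$.

### New results

Throughout, $2\le k\le n$. Consider the conditions

* **(A)** $(n-2k)\beta\le n$;
* **(B)** $\beta\ge k$;
* **(C)** $k=2$.

**Theorem 1.** *Let $\beta>0$ and $\alpha\ge k+\beta$, and assume one of* (A), (B), (C). *For every smooth closed star-shaped $k$-convex $M_0$, the flow (1.1) has a unique smooth star-shaped $k$-convex solution for all $t\ge0$. The hypersurfaces $M_t/\phi(t)$ converge in $C^\infty$ to a sphere centred at the origin, exponentially in the normalized time $-\gamma^{-1}\log\phi(t)$.*

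For every $n$ and $k$ this range strictly contains $(0,1]\cup[k,\infty)$. It is **the full range $\beta>0$ whenever $n\le2k+2$, or $n\le9$, or $k=2$.** I do not settle the remaining case, in which $k\ge3$, $n\ge\max\{10,2k+3\}$ and $\frac n{n-2k}<\beta<k$.

**Theorem 2.** *Let $\alpha>k+\beta$. Replace $|X|^{\alpha/\beta}$ in (1.1) by a smooth positive function $\psi(X,\nu)$ on $(\mathbb R^{n+1}\setminus\{0\})\times\mathbb S^n$, homogeneous of degree $\alpha/\beta$ in $X$. Assume* (A), *or* (C), *or* (B) *with $\psi$ independent of $\nu$. Then the conclusion of Theorem 1 holds, the limit being the unique smooth closed star-shaped $k$-convex solution of $\psi\sigma_k^{1/\beta}=\gamma u$.*

Condition (A) always holds for $\beta=1$. As a result, our estimate answers the question of Guan–Li–Li for star-shaped hypersurfaces, for all $k$ and $n$.

**Theorem 3.** *Let $M$ be a smooth closed star-shaped $k$-convex hypersurface with $\sigma_k(\kappa)=f(X,\nu)$, where $f>0$ is $C^2$ near the unit normal bundle of $M$. Then $|\kappa|\le C$, where $C$ depends only on $n$, $k$, $\sup|X|$, $\inf u$, $\inf f$ and $\|f\|_{C^2}$.*

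### Method

Section 3 proves a Jacobi inequality for the mean curvature $H$. It has constant $\min\{1,2k/n\}$ on all of $\Gamma_k$, and constant almost $1$ where $\kappa_k\ll H$. Section 4 proves a Bernstein theorem for Lipschitz graphs with $\sigma_k=0$. Section 5 combines this with the Krylov–Safonov local maximum principle to show that $\kappa_k\ll H$ holds automatically at a large maximum of the test function.

Several ideas come from earlier work. Jacobi inequalities for the trace with $k=2$ are used by Shankar–Yuan [SY], following Qiu. Related inequalities for $\kappa_1$ are in [Lu, Z, Yan], and the constant $2k/n$ appears in [Yan]. We use the recursion of Huisken–Sinestrari [HS], the two-point method of Ishii–Lions [IL], Tso's weight $u-u_0$, and speed-dependent test functions as in [LXZ]. Dinew–Kołodziej [DK] used blow-up and a Liouville theorem to obtain gradient estimates for complex Hessian equations.

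## 2. Preliminaries

For $\lambda\in\mathbb R^N$, let $(\lambda|p)$ denote $\lambda$ with its $p$-th entry deleted. Put $q_j=\sigma_j/\sigma_{j-1}$ and $\Gamma_0=\mathbb R^N$. We use the following standard facts; see [HS, LT].

**(F1)** $\Gamma_j$ is an open convex cone, stable under increasing any entry. If $\lambda\in\Gamma_j$, then $(\lambda|p)\in\Gamma_{j-1}$ and at least $j$ entries are positive. The function $\sigma_j^{1/j}$ is concave on $\Gamma_j$, also as a function of symmetric matrices. The function $q_j$ is concave on $\Gamma_{j-1}$.

**(F2)** For $m=0,1,2$, the sum $\sum_p\lambda_p^m\sigma_{j-1}(\lambda|p)$ equals $(N-j+1)\sigma_{j-1}$, $\ j\sigma_j$, and $\sigma_1\sigma_j-(j+1)\sigma_{j+1}$ respectively.

**(F3)** Let $\lambda\in\Gamma_{j-1}$ and $j\le N$. By Newton's inequalities, $iq_i/(N-i+1)$ is nonincreasing in $i\le j$, and $q_j$ is nondecreasing in each entry. If at most $j-1$ entries exceed $t\ge0$, then $q_j\le Nt$. (Send the $j-1$ largest entries to infinity.)

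**(F4)** If $\sigma_j(\lambda)=\sigma_{j+1}(\lambda)=0$, then $\lambda$ has at most $j-1$ nonzero entries. This follows from Rolle's theorem.

**(F5)** (Lin–Trudinger [LT].) If $\kappa\in\Gamma_k$, $\kappa_1\ge\dots\ge\kappa_n$ and $i\ge k$, then $\sigma_{k-1}(\kappa)\le C(n,k)\,\sigma_{k-1}(\kappa|i)$.

We always order $\kappa$ decreasingly and write
$$H=\sigma_1,\qquad S=\sigma_k,\qquad S_i=\sigma_{k-1}(\kappa|i),\qquad S_{ij}=\sigma_{k-2}(\kappa|ij)\quad(i\ne j).$$
Since $k\ge2$, we have $|\kappa|\le H$. Define the bounded scale-invariant function
$$\chi=\frac{\sum_iS_i\kappa_i^2}{H^{k+1}}=\frac{HS-(k+1)\sigma_{k+1}}{H^{k+1}}\ge0.$$

**Lemma 2.1.** *On $\Gamma_k$ the following hold.*

(i) *For each $\varepsilon>0$ there is $\delta>0$ such that $\chi<\delta$ implies $\kappa_k<\varepsilon H$.*

(ii) *If $\chi\ge\delta>0$, then $S_i\ge c_\delta H^{k-1}$ and $S_{ij}\ge c_\delta H^{k-2}$.*

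*Proof.* Work on the compact set $\overline\Gamma_k\cap\{H=1\}$. If $\chi=0$, then $S=\sigma_{k+1}=0$, so $\kappa_k=0$ by (F4). This gives (i).

For (ii) it suffices to show that $\chi>0$ implies $S_i,S_{ij}>0$. This is clear if $S>0$. If $S=S_i=0$, then $\sigma_k(\kappa|i)=0$. By (F4), $\kappa$ then has at most $k-1$ nonzero entries, so $\chi=0$. Hence $S_i>0$. Therefore $(\kappa|i)\in\Gamma_{k-1}$ and $S_{ij}>0$. ∎

## 3. A Jacobi inequality for the mean curvature

On a $k$-convex hypersurface with second fundamental form $h$, work in a principal frame and set
$$x=\nabla\log H,\qquad s=\nabla\log S,\qquad R_i=\frac{HS_i}S,\qquad J=\sum_iR_ix_i^2,$$
$$\mathcal Q=-\sum_l(\log S)''[\nabla_lh,\nabla_lh],\qquad \Lambda=\max\Big\{1,\frac n{2k}\Big\}.$$

**Proposition 3.1.** *We have $R_i\ge1$. There is $C_0=C_0(n,k)$ such that, with $\vartheta=C_0\kappa_k/H$:*

(a) $\mathcal Q\ge J/\Lambda$.

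(b) $\mathcal Q\ge(1-\vartheta)J$.

(c) *If $\beta\ge k$, then $\mathcal Q-|s|^2/\beta\ge\big(1-\frac1{\beta-k+1}-\vartheta\big)J$.*

(d) *If $k=2$, $\beta>1$ and $\vartheta\le\frac1{20}$, then $\mathcal Q-|s|^2/\beta\ge J-C(n,\beta)|x|^2$.*

Fix an index $i$ and $\xi\in\mathbb R^n$. Primes denote derivatives along $\kappa+t\xi$ at $t=0$, and $p$ runs over the indices different from $i$. Put
$$\lambda=(\kappa|i),\qquad q=q_k(\lambda),\qquad d=\frac S{S_i}=\kappa_i+q>0,\qquad \ell=H-d=\sigma_1(\lambda)-q,$$
$$w_p=\frac{S_{ip}}{S_i}>0,\qquad \mathcal B=-q''+2\sum_pw_p\xi_p^2.$$

**Lemma 3.2.** *We have $\ell>0$ and $(\ell')^2\le D\mathcal B$, where $D=\min\{\Lambda\ell,\ \frac34\ell+C_0\kappa_k\}$.*

*Proof.* Write $\sigma_1=\sigma_1(\lambda)>0$. By (F2),
$$\sum w_p=\frac{n-k+1}{q_{k-1}(\lambda)},\qquad\sum w_p\lambda_p=k-1,\qquad\sum w_p\lambda_p^2=\sigma_1-kq.\tag{3.1}$$

*First estimate.* We have $\partial_pq=1-(\lambda_p+q)w_p$, so $\ell'=\sum w_p(\lambda_p+q)\xi_p$. Since $q''\le0$, Cauchy–Schwarz gives $(\ell')^2\le D_1\mathcal B$, where
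$$2D_1=\sum w_p(\lambda_p+q)^2=\ell+(k-1)q+q^2\sum w_p.$$
If $k=n$, then $q=0$ and the lemma follows. So assume $k<n$.

*Second estimate.* The function $m_p=1/w_p=\lambda_p+q_{k-1}(\lambda|p)$ is concave. By (3.1),
$$k\ell=(k-1)\sigma_1+\sum\lambda_p^2/m_p.$$
Put $\eta_p=\xi_p-\lambda_pm_p'/m_p$. Then
$$(\lambda_p^2/m_p)'=w_p\lambda_p(\xi_p+\eta_p),\qquad(\lambda_p^2/m_p)''=2w_p\eta_p^2-\lambda_p^2m_p''/m_p^2\ge2w_p\eta_p^2.$$
Since $\ell''=-q''$, we obtain
$$k\ell'=\sum(k-1+w_p\lambda_p)\xi_p+\sum w_p\lambda_p\eta_p,\qquad \mathcal B\ge2\sum w_p\xi_p^2+\frac2k\sum w_p\eta_p^2.\tag{3.2}$$
Cauchy–Schwarz and (3.1) give $(\ell')^2\le D_2\mathcal B$, where
$$D_2=\sum\frac{m_p(k-1+w_p\lambda_p)^2}{2k^2}+\sum\frac{w_p\lambda_p^2}{2k}=\frac{k+1}{2k}\,\ell+\frac{(k-1)^2}{2k^2}\sum q_{k-1}(\lambda|p).$$

*The bound by $\Lambda\ell$.* Suppose $q>0$. By (F3),
$$q\sum w_p\le\frac{(k-1)(n-k)}k,\qquad q\le\frac{n-k}{k(n-1)}\sigma_1.$$
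The second inequality says that $n(k-1)q\le(n-k)\ell$. Hence $\ell>0$ and
$$2D_1\le\ell+\frac{n(k-1)}kq\le\frac nk\ell.\tag{3.3}$$
Suppose $q\le0$. Then $\ell\ge\sigma_1>0$, and (F3) gives $\sum q_{k-1}(\lambda|p)\le\frac{n-k}{k-1}\sigma_1$. Therefore
$$D_2\le\Big(\frac1k+\frac{k-1}k\cdot\frac n{2k}\Big)\ell\le\Lambda\ell.$$

*The bound by $\frac34\ell+C_0\kappa_k$.* There are three cases.

* If $i<k$, at most $k-2$ entries of $(\lambda|p)$ exceed $\kappa_k$. So $q_{k-1}(\lambda|p)\le n\kappa_k$ by (F3), and $D_2\le\frac34\ell+C\kappa_k$.
* If $i\ge k$ and $q>0$, then $q\le n\kappa_k$ by (F3). So (3.3) gives $2D_1\le\ell+C\kappa_k$.
* If $i\ge k$ and $q\le0$, then $|q|<\kappa_i\le\kappa_k$. By (F5), $\kappa_i\sigma_{k-2}(\lambda)\le\sigma_{k-1}(\kappa)\le CS_i$. Hence $|q|\sum w_p\le C$, and again $2D_1\le\ell+C\kappa_k$. ∎

*Proof of Proposition 3.1.* We have $R_i=H/d>1$. For each $i$ take $\xi=(h_{11i},\dots,h_{nni})$. Then $H'=Hx_i$ and $S'=Ss_i$. For a symmetric matrix $T$,
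$$S''[T,T]=\sum_{a\ne b}S_{ab}(T_{aa}T_{bb}-T_{ab}^2).\tag{3.4}$$
With the Codazzi equations this gives $\mathcal Q\ge\sum_i\mathcal Q_i$, where
$$\mathcal Q_i=-(\log S)''+\frac2S\sum_pS_{ip}\xi_p^2.$$
Put $e=d'/d$. Since $S=S_id$ and $S_i^{1/(k-1)}$ is concave,
$$\mathcal Q_i\ge\frac{(s_i-e)^2}{k-1}+e^2+\frac{\mathcal B}d.\tag{3.5}$$
Now $Hx_i=de+\ell'$. Lemma 3.2 and Cauchy–Schwarz give, for any $c_1,c_2>0$,
$$c_1e^2+c_2\frac{\mathcal B}d\ge\frac H{d/c_1+D/c_2}\,R_ix_i^2.\tag{3.6}$$
Since $d+D\le\min\{\Lambda,1+\vartheta\}H$, parts (a) and (b) follow. Part (c) follows from (3.5), (3.6) and
$$\frac{s_i^2}\beta\le\frac{(s_i-e)^2}{k-1}+\frac{e^2}{\beta-k+1}.$$

For (d), let $k=2$. Then $m_p=S_i=\sigma_1(\lambda)$, so $\xi_p-\eta_p=\lambda_p(s_i-e)$. Also
$$2\ell=S_i+|\lambda|^2/S_i\le n\sum w_p\lambda_p^2.$$
Hence (3.2) gives
$$(s_i-e)^2\le\frac{n\mathcal B}\ell=\frac n{R_i-1}\,\frac{\mathcal B}d.$$
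With $c_1=\frac{\beta-1}{2\beta}$ we have $s_i^2/\beta\le(1-c_1)e^2+C(s_i-e)^2$. So if $R_i\ge R_*(n,\beta)$ is large, then
$$\mathcal Q_i-\frac{s_i^2}\beta\ge c_1e^2+\frac9{10}\frac{\mathcal B}d\ge R_ix_i^2.$$
The last step uses (3.6) with $D\le\frac45H$ and $d/c_1\le H/9$.

If $R_i<R_*$, the concavity of $S/H$ gives $\mathcal Q_i\ge x_i^2+(s_i-x_i)^2$. Thus
$$\mathcal Q_i-\frac{s_i^2}\beta\ge-\frac{x_i^2}{\beta-1}\ge R_ix_i^2-Cx_i^2.\qquad∎$$

## 4. A Bernstein theorem

In this section $x,y$ denote points of $\mathbb R^n$. The principal curvatures $\kappa[v]$ of the graph of $v$ are the eigenvalues of $D^2v/\sqrt{1+|Dv|^2}$ relative to $g_{Dv}$, where $g_p=I+p\otimes p$.

Let $\mathcal V_L$ be the class of locally uniform limits $v:\mathbb R^n\to\mathbb R$ of smooth functions $v_j$, defined on balls exhausting $\mathbb R^n$, such that
$$|Dv_j|\le L,\qquad\kappa[v_j]\in\Gamma_k,\qquad\sigma_k(\kappa[v_j])\to0\ \text{ locally uniformly}.$$
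This class is invariant under $v\mapsto v_R=v(R\,\cdot)/R$.

**Theorem 4.1.** *If $v\in\mathcal V_L$, then $Dv$ takes its values a.e. in an affine subspace of dimension at most $k-1$.*

The first lemma says that the equation is strictly elliptic in a direction of negative curvature.

**Lemma 4.2.** *Let $\lambda\in\Gamma_k\subset\mathbb R^n$ be unordered, with $\lambda_1\le-\tau<0$. Then $\lambda+\tau(e_1-\frac1{2n}\mathbf 1)$ lies in $\Gamma_k$ and has $\sigma_k\ge(\tau/2)^k/k!$.*

*Proof.* Along $\lambda(t)=\lambda+t(e_1-\frac1{2n}\mathbf 1)$, $0\le t\le\tau$, the first entry is negative. As long as $\lambda(t)\in\Gamma_k$, we therefore have $\sigma_{j-1}(\lambda(t)|1)\ge\sigma_{j-1}(\lambda(t))$ for $j\le k$. By (F2), $\frac d{dt}\sigma_j\ge\frac12\sigma_{j-1}$. So the path stays in $\Gamma_k$, and integration gives the bound. ∎

**Lemma 4.3.** *Let $v\in\mathcal V_L$, $p_0\in\mathbb R^n$ and $\rho,m>0$. Suppose $|Dv-p_0|\le\rho$ a.e., so that*
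$$Z(x,y):=\rho|x-y|+p_0\cdot(x-y)-v(x)+v(y)\ge0.$$
*If $Z(x,0)\ge m$ for all $|x|=1$, then $|Dv-p_0|\le\rho-c$ a.e. in $B_c$. Here $c>0$ depends only on $n,L,p_0,\rho,m$.*

*Proof.* **The barrier.** Put $r=m/(8\rho)$. For $0\le s\le1$, $|y|\le2r$ and $N\ge1$, define
$$b_0(s,y)=s\big(1+\sqrt s-|y|^2/r^2\big),\qquad b=e^{Nb_0}-1,\qquad E=Ne^{Nb_0}.$$
Where $b>0$, we have $\partial_sb_0\ge\frac12\sqrt s$ and $\partial_s^2b_0=\frac34s^{-1/2}$. The other second derivatives of $b_0$ are bounded. Hence, where $b>0$,
$$b_{ss}\ge\tfrac14E\,(3s^{-1/2}+Ns)\ge\tfrac14N^{1/3}E,\qquad|D_yb|\le CEs,\qquad P:=D^2b+CE|dy|^2\ge0.\tag{4.1}$$
Here $P$ is a quadratic form in $(s,y)$. In this proof $C$ depends only on $n,L,p_0,r$, and $N$ will be fixed in terms of these quantities.

Let $\varepsilon=m/(2\max b)$. We claim that
$$Z(x,y)\ge\varepsilon\, b(|x-y|,y)\qquad\text{for }|x-y|\le1,\ |y|\le2r.\tag{4.2}$$
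This implies the lemma, because $b\ge\frac34s$ for $|y|\le r/2$.

Inequality (4.2) holds if $x=y$ or $|y|=2r$, since then $b\le0$. It holds if $|x-y|=1$, since then $Z\ge m-2\rho|y|\ge m/2$. Suppose it fails elsewhere, and define $Z_j$ using $v_j$ in place of $v$. For large $j$, the function $\varepsilon b-Z_j$ has an interior maximum $(x,y)$ at which $b>0$ and $s=|x-y|>0$.

**Derivatives at the maximum.** Put
$$e=\frac{x-y}s,\quad p=Dv_j(x),\quad\tilde p=Dv_j(y),\quad A=D^2v_j(x),\quad B=D^2v_j(y).$$
The first-order conditions are
$$p=p_0+(\rho-\varepsilon b_s)e,\qquad\tilde p-p=\varepsilon D_yb.$$
In particular $|\rho-\varepsilon b_s|\le C$. Varying $x$ alone gives
$$A\le\frac{\rho-\varepsilon b_s}s(I-e\otimes e)-\varepsilon b_{ss}\,e\otimes e.$$
Set $g=g_p$, $e_1=e/|e|_g$ and $\tau=\varepsilon b_{ss}/|e|_g^2$. Since $\operatorname{tr}_gA>0$, we obtain
$$A(e_1,e_1)\le-\tau,\qquad|A|+\tau\le C/s.$$

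Next vary $(x,y)$ in the direction $(\zeta+\sigma e,\zeta)$. Then $|x-y|$ changes linearly at rate $\sigma$, so
$$B(\zeta,\zeta)\ge A(\zeta+\sigma e,\zeta+\sigma e)+\varepsilon P(\sigma,\zeta)-C\varepsilon E|\zeta|^2.$$
Write $\zeta_1=g(\zeta,e_1)$. We average this inequality over the two choices $\sigma=0$ and $\sigma=-2\zeta_1/|e|_g$. For the second choice, $\zeta+\sigma e=\mathcal R\zeta$, where $\mathcal R$ is the $g$-orthogonal reflection sending $e_1$ to $-e_1$. Since $P\ge0$,
$$P(\sigma,\zeta)+P(0,\zeta)\ge\tfrac12P(\sigma,0)=\tfrac12b_{ss}\sigma^2.$$
With $\bar A=\frac12(A+\mathcal R^TA\mathcal R)$, we get
$$B(\zeta,\zeta)\ge\bar A(\zeta,\zeta)+\tau\zeta_1^2-C\varepsilon E|\zeta|^2.$$
By convexity, the $g$-eigenvalues $\lambda$ of $\bar A$ lie in $\Gamma_k$. Moreover $e_1$ is an eigenvector, with eigenvalue $\lambda_1\le-\tau$.

**The contradiction.** By (4.1), $\varepsilon E\le CN^{-1/3}\tau$. So for large $N$,
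$$B\ge B_0:=\bar A+\tau\big(\zeta_1^2-\tfrac1{4n}g\big).$$
The ordered eigenvalues of $B_0$ relative to $g_{\tilde p}$ and to $g_p$ differ by at most
$$C|\tilde p-p|\,|B_0|\le C\varepsilon E\le\frac\tau{4n},$$
again for large $N$. Hence the ordered $g_{\tilde p}$-eigenvalues of $B$ dominate the ordered entries of $\lambda+\tau(e_1-\frac1{2n}\mathbf 1)$. Since $\tau\ge\varepsilon/C$, Lemma 4.2 bounds $\sigma_k(\kappa[v_j])(y)$ below by a positive constant independent of $j$. This is a contradiction. ∎

*Proof of Theorem 4.1.* Assume $v(0)=0$. Let $K$ be the closed convex hull of the essential range of $Dv$, and let $h_K$ be its support function. Choose $R_i\to\infty$ with $v_{R_i}\to w$ locally uniformly. Then $w\le h_K$.

We first show that $w=h_K$ on the unit sphere. Fix a unit vector $e_0$ and $T>L$. Put $p_0=-Te_0$ and $\rho=\max_K|p-p_0|\ge T-L$.

Suppose $w(e)<\rho+p_0\cdot e$ for all unit vectors $e$. Then Lemma 4.3 applies to $v_{R_i}$ for all large $i$, with a fixed $m$. It gives $|Dv-p_0|\le\rho-c$ a.e. in $B_{cR_i}$, hence a.e. in $\mathbb R^n$. This contradicts the definition of $\rho$.

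So some unit vector $e$ satisfies $w(e)\ge\rho+p_0\cdot e\ge h_K(e)$. As $w(e)\le L$, we also have $T(1-e\cdot e_0)\le2L$. Letting $T\to\infty$ gives $w(e_0)=h_K(e_0)$.

Now suppose $\dim K\ge k$. Then $h_K(x)\ge p_1\cdot x+c|\pi x|$ for some $p_1$, some $c>0$, and an orthogonal projection $\pi$ of rank $k$. Let
$$F(x)=p_1\cdot x+\tfrac c2|\pi x|^2-\varepsilon|x|^2.$$
For small $\varepsilon>0$, the eigenvalues of $D^2F$ relative to $g_p$, for $|p|\le L$, lie in a compact subset of $\Gamma_k$. The function $w-F$ vanishes at $0$ and is at least $\varepsilon$ on the unit sphere.

Fix a large $i$, and let $\tilde v_j$ be the smooth approximants of $v_{R_i}$. For large $j$, the function $\tilde v_j-F$ has an interior minimum in $B_1$. There $D^2\tilde v_j\ge D^2F$, so $\sigma_k(\kappa[\tilde v_j])\ge c'>0$ with $c'$ independent of $j$. This is a contradiction. ∎

**Corollary 4.4.** *Given $K,\varepsilon>0$, there is $H_0$ with the following property. Let $M$ be closed, star-shaped and $k$-convex, with $|X|,1/u,S\le K$ and $H\le H_*$, where $H_*\ge H_0$. Then every intrinsic ball $\mathbf B\subset M$ of radius $1/H_*$ satisfies*
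$$H_*^{\,n-k-1}\int_{\mathbf B}\chi H^{k+1}\le\varepsilon.$$

*Proof.* Otherwise take a sequence of counterexamples with $H_*\to\infty$ and with centres $X_j$. At points within distance $1/(2K)$ of $X_j$ we have $\langle\nu,X_j\rangle\ge1/(2K)$. So near $X_j$ the hypersurface is a uniformly Lipschitz graph over a ball of uniform radius in $X_j^\perp$.

Translate $X_j$ to the origin and dilate by $H_*$. We obtain $k$-convex graphs $v_j$ over exhausting balls, with $Dv_j$ and $D^2v_j$ uniformly bounded and $\sigma_k\to0$ uniformly. A subsequence converges weakly-$*$ in $W^{2,\infty}_{\rm loc}$ to some $v\in\mathcal V_L$. By Theorem 4.1, $D^2v$ has rank at most $k-1$ a.e.

The function $\sigma_{k+1}(\kappa[v_j])$ is a sum of $(k+1)$-minors of the Jacobian of $Dv_j/\sqrt{1+|Dv_j|^2}$. Jacobian minors are weakly-$*$ continuous under weak-$*$ convergence in $W^{1,\infty}$ [Da, Chapter 8]. Hence
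$$\int_{B_1}\big(HS-(k+1)\sigma_{k+1}\big)(\kappa[v_j])\,dx\to0.$$
The integrand is $\chi H^{k+1}\ge0$, and the area elements are bounded. This is a contradiction. ∎

## 5. The curvature estimate

Consider the normalized flow
$$\partial_tX=-\Phi\nu+\gamma X,\qquad\Phi=\psi(X,\nu)S^{1/\beta}.\tag{5.1}$$

**Theorem 5.1.** *Let $M_t$, $0\le t\le T$, be a smooth closed star-shaped $k$-convex solution of (5.1). Suppose that $|X|$, $1/u$, $\Phi$, $1/\Phi$, and the derivatives of $\log\psi$ of orders $0,1,2$ are bounded by $K$ along the solution. Assume* (A), *or* (C), *or* (B) *with $\psi=\psi(X)$. Then*
$$H\le C\big(1+\max_{M_0}H\big),\qquad C=C(n,k,\beta,K).$$
*If the hypersurface $M_t$ does not depend on $t$, then $H\le C$.*

### 5.1 Evolution equations

The hypotheses give $c\le S\le C$, and hence $H\ge c$. We use $x,s,J,\mathcal Q,\vartheta$ from Section 3, and put
$$z=\log\Phi,\qquad y=\nabla z,\qquad \varpi=\frac\Phi{\beta H},\qquad a^{ij}=\frac{\partial\Phi}{\partial h_{ij}}=\varpi R_i\delta_{ij},\qquad\mathcal A=\sum_ia^{ii}\kappa_i^2.$$
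Write $|\xi|_a^2=a^{ij}\xi_i\xi_j$. Since $R_i\ge1$ and $\nabla_iu=\kappa_i\langle X,e_i\rangle$,
$$|x|_a^2=\varpi J,\qquad|y|_a^2\ge\varpi|y|^2,\qquad\mathcal A\ge\varpi|h|^2\ge cH,\qquad|\nabla u|_a^2\le C\mathcal A.\tag{5.2}$$
Let $V$ be the spherical gradient of $\log\psi$ in $\nu$, and set
$$\mathcal L=\partial_t-a^{ij}\nabla_i\nabla_j-\Phi\nabla_V.$$
Let $\iota=0$ if $\psi=\psi(X)$, and $\iota=1$ otherwise. The chain rule and the Codazzi equations give
$$s=\beta y+O(H^\iota),\qquad\nabla_i\nabla_j\log\psi=\nabla_Vh_{ij}+O(H^{1+\iota}).\tag{5.3}$$

We use the standard formulas (see [LXZ, §2 and §4])
$$\partial_t\nu=\nabla\Phi,\qquad\partial_th_i^j=\nabla_i\nabla^j\Phi+\Phi(h^2)_i^j-\gamma h_i^j,\qquad\nabla_i\nabla_ju=\nabla_{X^T}h_{ij}+h_{ij}-u(h^2)_{ij},$$
and Simons' identity
$$a^{pq}\nabla_i\nabla_jh_{pq}=a^{pq}\nabla_p\nabla_qh_{ij}+\mathcal Ah_{ij}-\tfrac k\beta\Phi(h^2)_{ij}.$$
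In an orthonormal frame they yield
$$\mathcal Lh_i^j=\Phi y_iy_j+\tfrac\Phi\beta(\log S)''[\nabla_ih,\nabla_jh]+\mathcal Ah_{ij}+(1-\tfrac k\beta)\Phi(h^2)_{ij}+O(H^{1+\iota}),\tag{5.4}$$
$$\mathcal Lu=\mathcal Au+\gamma u-(1+\tfrac k\beta)\Phi+\Phi\langle X^T,D_X\log\psi\rangle,\tag{5.5}$$
$$\mathcal L\Phi=\mathcal A\Phi+O(1),\qquad\mathcal L|X|^2=-2\operatorname{tr}a+O(1).$$
Consequently, for any smooth function $G$,
$$\mathcal L\log H=\varpi\big(\beta|y|^2-\mathcal Q+J\big)+\mathcal A+(\beta-k)\varpi|h|^2+O(H^\iota),\tag{5.6}$$
$$\mathcal LG(z)=G'\mathcal A-(G''-G')|y|_a^2+O(|G'|).\tag{5.7}$$

### 5.2 The curvature is nearly degenerate at a large maximum

Let $H_*$ be the maximum of $H$ over the whole solution. Consider
$$W=\log H+G(z)+\omega(u,|X|^2).$$
Here $G$ and $\omega$ are fixed functions, smooth on the compact ranges allowed by $K$, and
$$G''-G'>(1-1/\Lambda)\,G'^2.\tag{5.8}$$
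The phrase "$H_*$ is large" will mean $H_*\ge C(1+\max_{M_0}H)$ for a sufficiently large $C$. In the stationary case we regard the solution as defined for all $t\in\mathbb R$, and the phrase means $H_*\ge C$.

**Proposition 5.2.** *Let $\delta>0$. If $H_*$ is large, depending on $n,k,\beta,K,G,\omega,\delta$, then $\chi<\delta$ at every space-time maximum point of $W$.*

*Proof.* Suppose $\chi\ge\delta$ at a maximum point. For $\eta\in(0,1)$, to be chosen below, put
$$\widetilde W=W+\eta\chi,\qquad m=\max\widetilde W-\eta\delta/2,\qquad\Omega=\{\widetilde W>m\}.$$
Since $\max\widetilde W\ge\max W+\eta\delta$ and $\widetilde W-\log H$ is bounded,
$$\chi\ge\delta/2\quad\text{and}\quad H\ge cH_*\qquad\text{on }\Omega.\tag{5.9}$$
In the nonstationary case, $\overline\Omega$ therefore avoids $t=0$.

**Step 1: a differential inequality on $\Omega$.** By Lemma 2.1(ii), on $\Omega$ we have
$$cH^{k-1}I\le a\le CH^{k-1}I,\qquad S_{pq}\ge cH^{k-2}.$$
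By (3.4) and concavity,
$$\mathcal Q\ge S^{-1}\sum_l\sum_{p\ne q}S_{pq}h_{pql}^2,\qquad\mathcal Q\ge|s|^2/k.$$
By Codazzi, the first inequality controls every component of $\nabla h$ except the $h_{iii}$. These are controlled through $S_ih_{iii}=Ss_i-\sum_{p\ne i}S_ph_{ppi}$. Thus $|\nabla h|^2\le CH^{2-k}\mathcal Q$.

As a function of $h$, $\chi$ has first derivatives $O(H^{-1})$ and second derivatives $O(H^{-2})$. The matrix $-(\log S)''[\nabla_ih,\nabla_jh]$ is positive semidefinite with trace $\mathcal Q$. Put $\mathcal E=\varpi\mathcal Q$. Using (5.4), we get
$$|\nabla\chi|_a^2\le C\mathcal E,\qquad\mathcal L\chi\le C\big(\mathcal E+|y|^2/H+H^{k+1}\big).$$
Also $\mathcal L\omega+|\nabla\omega|_a^2\le CH^{k+1}$ and $|y|^2/H\le CH^{-k}|y|_a^2$. So (5.6) and (5.7) give, with $C$ independent of $\eta$,
$$\mathcal L\widetilde W\le|x|_a^2-(1-C\eta)\mathcal E-(G''-G'-CH^{-k})|y|_a^2+CH^{k+1}.$$

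By (5.8), we can fix $\sigma\in(0,\frac12)$ with $G''-G'\ge(1-1/\Lambda+3\sigma)G'^2+\sigma$. Proposition 3.1(a) says that $\mathcal E\ge|x|_a^2/\Lambda$. Since
$$x=-G'y+\nabla\widetilde W-\eta\nabla\chi-\nabla\omega,$$
Young's inequality gives
$$\begin{aligned}|x|_a^2-(1-2\sigma)\mathcal E&\le(1-1/\Lambda+2\sigma)|x|_a^2\\&\le(1-1/\Lambda+3\sigma)G'^2|y|_a^2+C_\sigma\big(|\nabla\widetilde W|_a^2+\eta^2\mathcal E+H^{k+1}\big).\end{aligned}$$
Fix $\eta$ with $C\eta+C_\sigma\eta^2\le2\sigma$. For large $H_*$ we conclude that
$$\mathcal L\widetilde W\le C_1|\nabla\widetilde W|_a^2+CH_*^{k+1}\qquad\text{on }\Omega.$$
Hence the $C^2$ function
$$U=\big(e^{C_1(\widetilde W-m)}-1\big)_+^3$$
satisfies $\mathcal LU\le CH_*^{k+1}$. Its maximum is the fixed constant $U_0=(e^{C_1\eta\delta/2}-1)^3$. In the nonstationary case, extend $U$ by zero to $t<0$.

**Step 2: $\Omega$ has definite measure at the curvature scale.** Parametrize $M_t$ radially over $\mathbb S^n$. This changes $\partial_t$ by a bounded vector field. Let $U$ attain its maximum at $(\theta_1,t_1)$. In normal coordinates $\theta$ on $\mathbb S^n$ centred at $\theta_1$, the induced metrics are uniformly equivalent to the Euclidean one. Their Christoffel symbols are $O(H_*)$.

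Put $\zeta=H_*\theta$ and $\tau=H_*^{k+1}(t-t_1)$. On $\Omega$,
$$U_\tau-\tilde a^{ij}U_{\zeta_i\zeta_j}-\tilde b^iU_{\zeta_i}\le C,\qquad cI\le\tilde a\le CI,\quad|\tilde b|\le C.$$
Outside $\Omega$, the first and second derivatives of $U$ vanish. So the same inequality holds there with $\tilde a=I$ and $\tilde b=0$.

We apply the Krylov–Safonov local maximum principle for subsolutions of uniformly parabolic equations with bounded measurable coefficients [Lb, Theorem 7.36]. On $Q_\rho=B_\rho\times(-\rho^2,0]$, $\rho\le1$, it gives
$$U_0=U(0,0)\le C\Big(\frac1{|Q_\rho|}\int_{Q_\rho}U+\rho^2\Big).$$
Fix $\rho$ small. Since $U\le U_0$, we obtain $|\Omega\cap Q_\rho|\ge c$.

Thus some time slice of $\Omega$ meets an intrinsic ball $\mathbf B$ of radius $1/H_*$ in a set of area at least $cH_*^{-n}$. By (5.9),
$$H_*^{\,n-k-1}\int_{\mathbf B}\chi H^{k+1}\ge c.$$
For large $H_*$ this contradicts Corollary 4.4. ∎

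### 5.3 Proof of Theorem 5.1

In each case we first fix $G$ and $\omega$. Suppose that $H_*$ is large, and work at a maximum point of $W$. There
$$H\ge cH_*,\qquad\mathcal LW\ge0,\qquad x=-G'y-\nabla\omega.$$
By Proposition 5.2 and Lemma 2.1(i), we may assume that $\vartheta$ is smaller than any constant chosen *after* $G$ and $\omega$. It suffices to deduce $H\le C$ at this point.

**Case (A).** Take $G=-\beta z+\varepsilon e^{2z}$ and $\omega=-N\log u$, where $0<2\varepsilon K^2\le\beta$. Then $|G'|\le\beta$ and $G''-G'=\beta+2\varepsilon\Phi^2$. Condition (A) says exactly that $(1-1/\Lambda)\beta\le1$, so (5.8) holds.

By (5.2), (5.6) and Proposition 3.1(b),
$$\mathcal L\log H\le\beta|y|_a^2+\vartheta|x|_a^2+C\mathcal A.$$
Also $|x|_a^2\le2\beta^2|y|_a^2+CN^2\mathcal A$. Adding the contributions of (5.5) and (5.7),
$$0\le(2\beta^2\vartheta-2\varepsilon\Phi^2)|y|_a^2+(C_2-N+C\vartheta N^2)\mathcal A+C(1+N),$$
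where $C_2$ is independent of $N$. Take $N=C_2+2$. For small $\vartheta$ we get $\mathcal A\le C$, and so $H\le C$.

**Preparation for (B) and (C).** Take $G=\varepsilon e^{2z}$, which satisfies (5.8) for small $\varepsilon$. By (5.2) and (5.3),
$$\varpi\beta|y|^2-\varpi|s|^2/\beta\le CH^{\iota-1}|y|\le\varepsilon\Phi^2|y|_a^2+C_\varepsilon H^\iota.$$
Hence
$$\begin{aligned}\mathcal L(\log H+G)\le{}&\varpi\big(|s|^2/\beta-\mathcal Q+J\big)-\varepsilon\Phi^2|y|_a^2\\&+(1+2\varepsilon\Phi^2)\mathcal A+(\beta-k)\varpi|h|^2+C_\varepsilon H^\iota.\end{aligned}\tag{5.10}$$

**Case (B), with $\iota=0$.** Put $N_0=\beta-k+1$ and $u_0=1/(2K)$. The ratio $u/(u-u_0)$ is bounded below by a constant greater than $1$. So we can fix $N\in(0,N_0)$ and $c_0>0$ with
$$\frac{Nu}{u-u_0}\ge N_0+2c_0.$$
Take $\omega=-N\log(u-u_0)$. By (5.5),
$$\mathcal L\omega\le-(N_0+2c_0)\mathcal A-\tfrac1N|\nabla\omega|_a^2+C.$$

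Fix $\theta\in(1/N_0,1/N)$. For $\vartheta\le\theta-1/N_0$, Proposition 3.1(c) bounds the first term on the right of (5.10) by
$$\theta|x|_a^2\le\tfrac1N|\nabla\omega|_a^2+C\varepsilon^2|y|_a^2.$$
By (5.2), $\mathcal A+(\beta-k)\varpi|h|^2\le N_0\mathcal A$. Therefore
$$0\le(C\varepsilon^2-\varepsilon\Phi^2)|y|_a^2+(2\varepsilon\Phi^2-2c_0)\mathcal A+C_\varepsilon.$$
For small fixed $\varepsilon$ this gives $\mathcal A\le C$, and so $H\le C$.

**Case (C).** By case (A) we may assume $\beta>1$. Take $\omega=-2\log u+N|X|^2$. Since $k=2$,
$$\operatorname{tr}a=\frac{(n-1)\Phi H}{\beta S}\ge cH.$$
Thus $\mathcal L\omega\le-2\mathcal A-cNH+C(1+N)$. Proposition 3.1(d) bounds the first term on the right of (5.10) by
$$C\varpi|x|^2\le C\varepsilon^2|y|_a^2+CH+CN^2.$$
Also $\varpi|h|^2\le CH$. For small fixed $\varepsilon$, independent of $N$, we obtain
$$0\le(C_\varepsilon-cN)H+C(1+N^2).$$
Taking $N$ large gives $H\le C$. ∎

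*Proof of Theorem 3.* Take $\beta=1$ and $\psi=\gamma\langle X,\nu\rangle/f(X,\nu)$. Then $\Phi=\gamma u$ on $M$, so the velocity in (5.1) is the tangent field $\gamma X^T$. Thus $M$ is a stationary solution. Condition (A) holds, and Theorem 5.1 gives $|\kappa|\le H\le C$. ∎

## 6. Proof of Theorems 1 and 2

For Theorem 1, put $\psi=|X|^{\alpha/\beta}$. Dividing by $\phi(t)$ and passing to the normalized time turns the flow into (5.1). Write $X=e^{\varphi(\theta,t)}\theta$ with $\theta\in\mathbb S^n$. By homogeneity, (5.1) is equivalent to the scalar equation
$$\varphi_t=\gamma-Y,\qquad Y=\frac\Phi u=e^{\mu\varphi}\mathcal F(\theta,D\varphi,D^2\varphi).\tag{6.1}$$
This equation is strictly parabolic on $k$-convex graphs. So it has a unique maximal smooth $k$-convex solution.

**Lower-order bounds.** Differentiating (6.1) in time gives
$$Y_t=\hat a^{ij}D_{ij}Y+\hat b^iD_iY+\mu Y(\gamma-Y),\qquad\hat a>0.\tag{6.2}$$
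The maximum principle gives $c\le Y\le C$.

If $\mu>0$, comparison with the logistic equation gives
$$|\varphi_t|=|Y-\gamma|\le Ce^{-\mu\gamma t},\tag{6.3}$$
so $\varphi$ is bounded. If $\mu=0$, we are in the setting of Theorem 1. Then constants solve (6.1), and $\varphi$ is bounded by comparison.

Euler's relation gives $\langle X^T,D_X\log\psi\rangle=\alpha/\beta-u\langle\nu,D_X\log\psi\rangle$. Since $\Phi=Yu$, the identity (5.5) yields
$$\mathcal Lu\ge\gamma u+\mu\Phi-C\Phi u\ge\gamma u-Cu^2.$$
Hence $u\ge c$, and so $c\le\Phi\le C$.

**Long-time existence.** Theorem 5.1 now bounds $H$ uniformly in time. Since $S\ge c$, the curvatures stay in a compact subset of $\Gamma_k$. So (6.2) is uniformly parabolic with bounded coefficients.

Higher regularity follows by the standard argument for powers of concave speeds (compare [An]). The Krylov–Safonov estimate makes $Y$ uniformly Hölder continuous. On each time slice, $\varphi$ solves
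$$S^{1/k}=(uY/\psi)^{\beta/k}.$$
This is a uniformly elliptic concave equation with Hölder data. The Evans–Krylov–Caffarelli estimate [CC, Chapters 6 and 8] gives a uniform spatial $C^{2,\epsilon}$ bound. Interpolating with $|\varphi_t|\le C$ gives Hölder continuity of $D^2\varphi$ in time. Parabolic Schauder estimates then bound all derivatives uniformly. In particular the solution exists for all time.

**Convergence for $\mu>0$.** By (6.3) and interpolation, $\varphi$ converges exponentially in $C^\infty$ to a $k$-convex solution of $Y=\gamma$.

Let $\varphi_1,\varphi_2$ be two such solutions. At a maximum of $\varphi_1-\varphi_2$ we have $\mathcal F[\varphi_1]\ge\mathcal F[\varphi_2]$, so $\varphi_1\le\varphi_2$ there. By symmetry $\varphi_1=\varphi_2$. For $\psi=|X|^{\alpha/\beta}$ the solution is the unit sphere.

**Convergence for $\mu=0$.** Here $\mathcal F(\theta,0,0)=\gamma$. For fixed $\varphi$ and $D\varphi$, the Weingarten map is affine in $D^2\varphi$. At $D^2\varphi=0$ it is a positive multiple of the identity. By convexity of $\Gamma_k$, the path
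$$(D\varphi,D^2\varphi)\to(D\varphi,0)\to(0,0)$$
stays in a fixed compact set of $k$-convex jets. Integrating the derivative of $\mathcal F$ along it gives
$$\varphi_t=\bar a^{ij}D_{ij}\varphi+\bar b^iD_i\varphi,$$
a uniformly parabolic equation with bounded coefficients.

The Krylov–Safonov Harnack inequality on $\mathbb S^n$ gives $\operatorname{osc}\varphi(\cdot,t+1)\le(1-c)\operatorname{osc}\varphi(\cdot,t)$. Also $\max\varphi$ is nonincreasing and $\min\varphi$ is nondecreasing. So $\varphi$ converges exponentially to a constant, and by interpolation it does so in $C^\infty$. This completes the proofs of Theorems 1 and 2. ∎
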